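\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand\fa{\mathfrak a}
\newcommand\F{\mathcal F}
\newcommand\J{\mathcal J}
\newcommand\PW{\mathrm{PW}}
\newcommand\co{\operatorname{co}}
\newcommand\ip[2]{\langle #1,#2\rangle}

\title[Product formula in arbitrary dimension]{Opdam's hypergeometric functions:\\ a bounded product formula for all root systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G_\lambda$ be Opdam's hypergeometric functions, for an arbitrary root system and an arbitrary multiplicity $k\ge0$. We prove that $G_\lambda(x)G_\lambda(y)$ is the integral of $G_\lambda$ against a real measure whose total variation is bounded independently of $x$ and $y$. This measure is carried by the Weyl group orbit of the Horn polytope of $(x,y)$. We also obtain a bounded product formula for the Dunkl kernel of every finite reflection group. Consequently, trigonometric and rational Dunkl translations are uniformly bounded on $L^p$ for all $1\le p\le\infty$.
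\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a crystallographic root system, reduced or not, in a Euclidean space $\fa$ of dimension $n$. Let $W$ be its Weyl group, $R^+$ a positive subsystem, $k\ge0$ a multiplicity function and $\rho=\frac12\sum_{\alpha\in R^+}k_\alpha\alpha$. Opdam's function $G_\lambda$, where $\lambda\in\fa_{\mathbb C}$, is the analytic solution of
\begin{equation}\label{eigen}
T_\xi G_\lambda=\ip\lambda\xi\,G_\lambda\quad\forall\,\xi\in\fa,\qquad G_\lambda(0)=1,
\end{equation}
where
$$
T_\xi f(x)=\partial_\xi f(x)+\sum_{\alpha\in R^+}k_\alpha\ip\alpha\xi\,\frac{f(x)-f(s_\alpha x)}{1-e^{-\ip\alpha x}}-\ip\rho\xi f(x).
$$
In dimension $1$, Anker, Ayadi and Sifi \cite{AAS} constructed compactly supported signed measures $\mu_{x,y}$ such that
\begin{equation}\label{prod}
G_\lambda(x)\,G_\lambda(y)=\int_\fa G_\lambda(z)\,d\mu_{x,y}(z)\quad\forall\,\lambda\in\fa_{\mathbb C},
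\qquad\sup_{x,y\in\fa}\|\mu_{x,y}\|<\infty.
\end{equation}
Its rational limit is R\"osler's formula \cite{R1} for the Dunkl kernel on the line, for which the best bound is given in \cite{AmAS}.

In higher dimension $\mu_{x,y}$ exists as a compactly supported distribution. Whether it is a uniformly bounded measure is a long-standing question, in the trigonometric and in the rational setting. So is the boundedness of the associated translations on $L^p$ for $p\ne2$; see \cite{An}, \cite{DH} and, for a recent mention, \cite{GSZ}. Product formulas are known for radial averages of the Dunkl kernel \cite{R2}. They are also known for the $W$-invariant functions, when $k$ comes from a symmetric space or belongs to certain families of type $BC$ \cite{R3}, \cite{V}. McSwiggen and Sahi \cite{MS} have recently represented a single function $G_\lambda(x)$ as the Laplace transform of a positive measure. As far as we know, \eqref{prod} was available only in rank one and for products of rank one systems.

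We prove \eqref{prod} for all $R$ and all $k\ge0$ (Theorem \ref{main}). We show moreover that the support of $\mu_{x,y}$ obeys the Horn inequalities, and we determine when $\mu_{x,y}$ is absolutely continuous. We then prove \eqref{prod} for the Dunkl kernel of any finite reflection group, crystallographic or not (Theorem \ref{rational}). Unlike in dimension $1$, neither the kernel nor the bound is explicit. We do not address the positivity of the $W$-averaged measures, which is conjectured in \cite{R2} in the rational case.

The proof is an induction on the rank, in the spirit of Harish-Chandra's descent. We cut the spectral variable into pieces where $|\lambda|\approx N$ and where $\lambda$ approaches only the walls of a proper parabolic subsystem $L$. On such a piece, we pass from $R$ to $L$, multiply by means of the product formula for $L$, and pass back to $R$. The total cost is a ratio of weights, which is at most $1$ by a matrix inequality of Rotfel'd. In each range of scales, either this ratio decays geometrically or the Horn polytope is thin. In both cases the pieces can be summed.

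Section 2 collects the facts that we need about $G_\lambda$ and Horn polytopes. The product formula is proved in Section 3 for $G_\lambda$ and in Section 4 for the Dunkl kernel. Section 5 draws the consequences for translations and convolution.

\section{Preliminaries}

Roots of multiplicity zero do not enter \eqref{eigen}. We discard them and \emph{assume from now on that $k>0$}. The system $R$ is not required to span $\fa$.

Let $B_r$ be the closed ball of radius $r$ centered at $0$, and let $x^+$ be the dominant element of $Wx$. Set
$$
d(x,y)=\min_{w\in W}|x-wy|=|x^+-y^+|,\qquad
\varrho(x)=\max_{w\in W}\ip{w\rho}x,\qquad\gamma=\sum_{\alpha\in R^+}k_\alpha .
$$
Let $R_0=\{\alpha\in R:2\alpha\notin R\}$, $\lambda_\alpha=\ip\lambda{\alpha^\vee}$, $b_\alpha=k_\alpha+\frac12k_{\alpha/2}$ and $\bar k_\alpha=k_\alpha+k_{\alpha/2}$, where $k_{\alpha/2}=0$ if $\alpha/2\notin R$. The constants implied by $\lesssim$ and $\asymp$ depend only on $R$, $k$ and on fixed auxiliary functions and exponents.

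\subsection*{The Opdam--Cherednik transform}
The results in this paragraph are due to Opdam \cite{Op} and, for the scalar form of the inversion formula, to Cherednik \cite{Ch}. See also \cite{Sch} and \cite[Section 4]{An}.

The function $G_\lambda(x)$ is entire in $\lambda$ and holomorphic in $x$ in a tube $|\operatorname{Im}x|<\varepsilon_0$. In this tube
\begin{equation}\label{tube}
|G_\lambda(x)|\lesssim e^{|\lambda|\,|\operatorname{Im}x|}\qquad\forall\,\lambda\in i\fa .
\end{equation}
We have $G_{-\rho}=1$. If $\alpha$ is a simple root of $R_0$, the relation $s_\alpha T_\xi-T_{s_\alpha\xi}s_\alpha=-b_\alpha\ip\alpha\xi$ gives
\begin{equation}\label{hecke}
(\lambda_\alpha+b_\alpha)\,G_{s_\alpha\lambda}(x)=\lambda_\alpha G_\lambda(s_\alpha x)+b_\alpha G_\lambda(x).
\end{equation}
Let $A(x)=\prod_{\alpha\in R^+}|2\sinh\frac{\ip\alpha x}2|^{2k_\alpha}$ and, with a suitable constant $c_0>0$,
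$$
\sigma(\lambda)=c_0\prod_{\alpha\in R}\frac{\Gamma(\lambda_\alpha+\frac12k_{\alpha/2}+k_\alpha)}{\Gamma(\lambda_\alpha+\frac12k_{\alpha/2})},\qquad
\nu(\lambda)=\sigma(\lambda)\prod_{\alpha\in R_0^+}\Bigl(1-\frac{b_\alpha}{\lambda_\alpha}\Bigr).
$$
Define
$$
\F f(\lambda)=\int_\fa f(x)G_\lambda(x)A(x)\,dx,\qquad
\J F(x)=\int_{i\fa}F(\lambda)G_\lambda(-x)\nu(\lambda)\,d\lambda .
$$
The transform used in \cite{AAS} is $\F\check f$, where $\check f(x)=f(-x)$.

For a compact set $\Sigma\subset\fa$, let $\PW(\Sigma)$ be the space of Laplace transforms $\int e^{\ip\lambda v}f(v)\,dv$ of smooth functions $f$ supported in $\Sigma$. The Paley--Wiener theorem and the inversion formula state that, \emph{if $\Sigma$ is convex and $W$-invariant, $\F$ maps the smooth functions supported in $\Sigma$ bijectively onto $\PW(\Sigma)$, with inverse $\J$}. (This is proved in \cite{Op} for the convex hulls $\Sigma=\co(Wv)$. The general case follows by using arbitrarily fine partitions of unity, and a Euclidean Fourier transform along $R^\perp$.) The Plancherel formula implies
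\begin{equation}\label{bessel}
\int_{i\fa}|\F f(\lambda)|^2\sigma(\lambda)\,d\lambda\lesssim\int_\fa|f(x)|^2A(x)\,dx .
\end{equation}

By Stirling's formula,
\begin{equation}\label{sigma}
\sigma(\lambda)\asymp\prod_{\alpha\in R_0^+}|\lambda_\alpha|^2(1+|\lambda_\alpha|)^{2\bar k_\alpha-2}\qquad\forall\,\lambda\in i\fa .
\end{equation}
Moreover $\nu(\lambda)=c_0\prod_{\alpha\in R_0^+}\nu_\alpha(\lambda_\alpha)$. Here each $\nu_\alpha$ is meromorphic, has only real zeros and poles, and has a simple zero at $0$. It satisfies $|\nu_\alpha(t)|\asymp|t|^{2\bar k_\alpha}$ at infinity in every closed sector avoiding the real axis.

\begin{lemma}\label{laplace}
For every $x\in\fa$ there is a positive measure $\pi_x$ on $\co(Wx)$ such that $G_\lambda(x)=\int e^{\ip\lambda v}d\pi_x(v)$. Moreover $\int e^{\varrho}\,d\pi_x\le|W|^2$.
\end{lemma}

\begin{proof}
The first claim is the main theorem of \cite{MS}. We include a short argument. The functions $\Phi_w(t)=G_\lambda(twx)$ satisfy
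$$
\Phi_w'=\ip{\lambda+\rho}{wx}\Phi_w+\sum_{\alpha\in R^+,\ \ip\alpha{wx}\ne0}\frac{k_\alpha\ip\alpha{wx}}{1-e^{-t\ip\alpha{wx}}}\,(\Phi_{s_\alpha w}-\Phi_w).
$$
The coefficients in the sum are positive. They are the jump rates of a Markov chain $(w_t)_{0<t\le1}$ on $W$, which we run backwards in time from $w_1=1$. Apply the Feynman--Kac formula on $[\varepsilon,1]$ and let $\varepsilon\to0$. This gives $G_\lambda(x)=\mathbb E\exp\ip{\lambda+\rho}{\int_0^1w_tx\,dt}$, as required.

By \eqref{hecke}, $\sum_wG_\lambda(wx)$ is $W$-invariant in $\lambda$. It is therefore equal to $|W|$ on $W\rho=W(-\rho)$. As its terms are positive there, $\int e^\varrho d\pi_x\le\sum_wG_{w\rho}(x)\le|W|^2$.
\end{proof}

In particular, multiplication by $G_\bullet(x):\lambda\mapsto G_\lambda(x)$ maps $\PW(\Sigma)$ into $\PW(\Sigma+\co(Wx))$.

\subsection*{Weights}
For $N\ge1$, let
$$
\vartheta_N(t)=(1+N\min\{t,1\})\,e^{t/2},\qquad
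\Theta_N(x)=\prod_{\alpha\in R^+}\vartheta_N(|\ip\alpha x|)^{k_\alpha}.
$$
Then
\begin{equation}\label{ATheta}
A(x)\lesssim N^{-2\gamma}\,\Theta_N(x)^2,
\end{equation}
and the two sides are comparable if $|\ip\alpha x|\gtrsim1/N$ for all $\alpha$. The exponential factors in $\Theta_N$ multiply to $e^\varrho$, and $\varrho$ is a $W$-invariant seminorm. Hence
\begin{equation}\label{moderate}
\Theta_N(z)\lesssim(1+Nd(x,z))^\gamma\,\Theta_N(x)\qquad\text{if }z\in\co(Wx)+B_1 .
\end{equation}
Let $\mathbf G_\lambda(x)$ denote the vector $(G_\lambda(wx))_{w\in W}$.

\begin{lemma}\label{diag}
Let $D>n+2\gamma$. For all $N\ge1$ and $x\in\fa$,
$$
\int_{i\fa}(1+|\lambda|/N)^{-D}\,|\mathbf G_\lambda(x)|^2\,\sigma(\lambda)\,d\lambda\lesssim N^{n+2\gamma}\,\Theta_N(x)^{-2}.
$$
\end{lemma}

\begin{proof}
Since $\Theta_N$ increases with $N$, a dyadic decomposition reduces us to the integral over $|\lambda|\le N$. For such $\lambda$, \eqref{eigen} gives $|\nabla\mathbf G_\lambda|\lesssim N|\mathbf G_\lambda|$ at all points of a small tube around $\fa$ where every root has modulus $\gtrsim1/N$.

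Fix a regular unit vector $\xi$. As $R$ is finite, there is $0<r<\varepsilon_0/2N$ such that $\bigl||\ip\alpha x|-r|\ip\alpha\xi|\bigr|\gtrsim1/N$ for all $\alpha$. Put $x_1=x+r\xi$. The maximum principle, followed by Gronwall's inequality along the circle $x+re^{it}\xi$, gives $|\mathbf G_\lambda(x)|\lesssim|\mathbf G_\lambda(x_1)|$.

By Gronwall's inequality again, $|\mathbf G_\lambda-\mathbf G_\lambda(x_1)|\le\frac12|\mathbf G_\lambda(x_1)|$ on $B=x_1+B_{c/N}$, for a small constant $c>0$. With $V=\int_BA$, we get $V|\mathbf G_\lambda(x)|\lesssim|\int_B\mathbf G_\lambda A|$. Now \eqref{bessel}, applied to the indicator functions of the balls $wB$, bounds the integral by a multiple of $V^{-1}$. Finally $V\asymp N^{-n-2\gamma}\Theta_N(x)^2$.
\end{proof}

\subsection*{Horn polytopes}
Let $U$ be a compact connected Lie group whose Lie algebra $\mathfrak u$ has Cartan subalgebra $\fa$ and root system $R_0$. Extend the inner product of $\fa$ to an invariant one on $\mathfrak u$. In terms of the adjoint action, set
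$$
H(x,y)=\fa\cap(Ux+Uy).
$$
This set is compact and $W$-invariant. Its dominant part is the Horn polytope. In dimension $1$ it is defined by $||x|-|y||\le|z|\le|x|+|y|$. We shall use three facts, the first two of which can be found in \cite{KLM}.
\begin{itemize}
\item[(H1)] The dominant triples $(x,y,z)$ with $z\in H(x,y)$ form a closed convex cone.
\item[(H2)] $H(x,y)$ depends only on the reflection group $W$. Thus it is unchanged if a component of $R_0$ is replaced by its dual.
\item[(H3)] $H(x,y)\subset H(x',y')+B_r$ for $r=d(x,x')+d(y,y')$.
\end{itemize}
The last one holds because $d(z,z')$ is the distance between $Uz$ and $Uz'$.

\section{Product formula for $G_\lambda$}

\begin{theorem}\label{main}
There is a constant $C=C(R,k)$ with the following property. For all $x,y\in\fa$ there is a unique compactly supported real measure $\mu_{x,y}$ such that
$$
G_\lambda(x)\,G_\lambda(y)=\int_\fa G_\lambda(z)\,d\mu_{x,y}(z)\qquad\forall\,\lambda\in\fa_{\mathbb C}.
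$$
It depends weakly continuously on $(x,y)$, and
\begin{itemize}
\item[(i)] $\operatorname{supp}\mu_{x,y}\subset H(x,y)$,
\item[(ii)] $\mu_{x,y}(\fa)=1$ and $\|\mu_{x,y}\|\le C$,
\item[(iii)] $\mu_{x,y}$ is absolutely continuous if and only if $H(x,y)$ has an interior point.
\end{itemize}
\end{theorem}

By the inversion formula, the only candidate is the distribution
\begin{equation}\label{mu}
\ip{\mu_{x,y}}f=\int_{i\fa}\F\check f(\lambda)\,G_\lambda(x)G_\lambda(y)\,\nu(\lambda)\,d\lambda,\qquad f\in C_c^\infty(\fa).
\end{equation}
For a rapidly decreasing function $h$ on $i\fa$, let
$$
K_h(x,y,z)=\J[h\,G_\bullet(x)G_\bullet(y)](z).
$$
If $h\to1$ boundedly and pointwise, then $K_h(x,y,\cdot)A\to\mu_{x,y}$ in the sense of distributions.

We argue by induction on the rank. If $R$ is empty, $\mu_{x,y}$ is the Dirac mass at $x+y$. In general $G_\lambda$ is an exponential along $R^\perp$, so we may \emph{assume that $R$ spans $\fa$}.

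Throughout, $L=R\cap\varpi^\perp$, with $\varpi\in\fa\smallsetminus\{0\}$, is a proper parabolic subsystem. We equip it with $L^+=L\cap R^+$ and with the restriction of $k$. Its Weyl group is $W_L$, and the other objects attached to it carry a superscript $L$. By induction, Theorem \ref{main} holds for $L$. Clearly $H^L(\eta,\eta')\subset H(\eta,\eta')$. Set
$$
\theta_N=\frac{\Theta_N}{\Theta_N^L},\qquad\delta=\gamma-\gamma^L,\qquad q_L(\lambda)=\prod_{\alpha\in R_0\smallsetminus L}\lambda_\alpha .
$$
The polynomial $q_L$ is $W_L$-invariant.

We pass between $R$ and $L$ by means of the kernels
$$
P_h(x,\eta)=\J^L[h\,G_\bullet(x)](\eta),\qquad Q_h(\zeta,z)=\J[h\,G^L_\bullet(\zeta)](z).
$$
They are related by
\begin{equation}\label{PQ}
Q_h(-\eta,-x)=P_{h\nu/\nu^L}(x,\eta).
\end{equation}
For a Paley--Wiener function $h$, we have $h(\lambda)G_\lambda(x)=\int P_h(x,\eta)G^L_\lambda(\eta)A^L(\eta)\,d\eta$. Hence, for three such functions, the product formula for $L$ gives
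\begin{equation}\label{descent}
\begin{aligned}
K_{h_1h_2h_3}(x,y,z)=\iint&P_{h_1}(x,\eta)\,P_{h_2}(y,\eta')\\
&\times\Bigl\{\int Q_{h_3}(\zeta,z)\,d\mu^L_{\eta,\eta'}(\zeta)\Bigr\}A^L(\eta)A^L(\eta')\,d\eta\,d\eta' .
\end{aligned}
\end{equation}

\subsection*{Inequalities on Horn polytopes}
Let $\delta(\eta)$ be the sum of the $k_\alpha$ over the roots $\alpha\in R^+\smallsetminus L$ with $\ip\alpha\eta\ne0$. Let $k_*=\min_\alpha k_\alpha$.

\begin{lemma}\label{horn}
Let $\zeta\in H^L(\eta,\eta')$.
\begin{itemize}
\item[(i)] $\theta_N(\zeta)\le\theta_N(\eta)\,\theta_N(\eta')$ for every $N\ge1$.
\item[(ii)] Either $\delta(\zeta)\le\delta(\eta)+\delta(\eta')-k_*$, or $H(\eta,\eta')$ lies in a union of $|W|$ affine hyperplanes.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $O$ be a $W$-orbit in $R$. It is proportional to the set of short roots of an irreducible component of $R_0$, or of the dual of this component. (All roots are short in the simply laced case.) By (H2), applied to $L$, we may assume the former while dealing with $O$.

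Consider the representation whose highest weight is the dominant short root. Its nonzero weights are the short roots, each with multiplicity one. The sum of the weight spaces on which $\varpi$ is positive is stable under the centralizer $\mathfrak l$ of $\varpi$ in $\mathfrak u$, whose root system is $L\cap R_0$. On this space we obtain Hermitian operators $X$, $Y$ and $X+Y$ with eigenvalues $\ip\alpha\eta$, $\ip\alpha{\eta'}$ and $\ip\alpha\zeta$ respectively, where $\alpha\in O$ and $\ip\alpha\varpi>0$. Up to signs, these $\alpha$ are the elements of $O\cap R^+\smallsetminus L$.

Rotfel'd's inequality \cite[Theorem IV.2.14]{Bh} states that
$$
\operatorname{tr}f(|X+Y|)\le\operatorname{tr}f(|X|)+\operatorname{tr}f(|Y|)
$$
for every concave function $f:[0,\infty)\to[0,\infty)$ with $f(0)=0$. Take $f=\log\vartheta_N$, multiply by the value of $k$ on $O$, and sum over $O$.

(ii) For each $O$ we also have $\operatorname{rank}(X+Y)\le\operatorname{rank}X+\operatorname{rank}Y$. If one of these inequalities is strict, the first alternative holds. Assume that they are all equalities.

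Let $U_L\subset U$ be the connected subgroup with Lie algebra $\mathfrak l$, and let $\mathfrak m=\mathfrak l^\perp$. Write now $\zeta=X+Y$ with $X\in U_L\eta$ and $Y\in U_L\eta'$. Summing over the orbits in $R_0$, we see that the rank of $\operatorname{ad}\zeta$ on $\mathfrak m$ is the sum of the ranks of $\operatorname{ad}X$ and $\operatorname{ad}Y$ on $\mathfrak m$. The linear map
$$
\mathfrak m\to[\mathfrak m,X]\times[\mathfrak m,Y],\qquad Z\mapsto([Z,X],[Z,Y])
$$
has at least this rank, so it is onto. Therefore
$$
U\times U_LX\times U_LY\to UX\times UY,\qquad(u,X',Y')\mapsto(uX',uY')
$$
is a submersion at $(1,X,Y)$. Thus, for $(X',Y')$ in a nonempty open subset of $UX\times UY$, the sum $X'+Y'$ is conjugate to a point $z\in H^L(\eta,\eta')$. Every such point satisfies $\ip\varpi z=\ip\varpi{\eta+\eta'}$.

By Chevalley's theorem, $\prod_{w\in W}(\ip{w\varpi}z-\ip\varpi{\eta+\eta'})$ extends to an invariant polynomial $p$ on $\mathfrak u$. The analytic function $p(X'+Y')$ vanishes on an open subset of the connected manifold $UX\times UY$, hence everywhere. So $p=0$ on $H(\eta,\eta')$.
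\end{proof}

\subsection*{Estimates of $P_h$ and $Q_h$}
The Paley--Wiener theorems for $L$ and for $R$ restrict the same integral \eqref{PQ} in opposite directions.

\begin{lemma}\label{vanish}
There is $C_0>0$ such that, whenever $d(x,\eta)>C_0r$, either $P_h(x,\eta)=0$ for all $h\in\PW(B_r)$, or $Q_h(-\eta,-x)=0$ for all $h\in\PW(B_r)$.
\end{lemma}

\begin{proof}
For $h\in\PW(B_r)$, these two theorems give
\begin{equation}\label{onesided}
\begin{aligned}
P_h(x,\eta)\ne0&\implies\eta\in\co(Wx)+B_r,\\
Q_h(\zeta,z)\ne0&\implies z\in\co(W\zeta)+B_r .
\end{aligned}
\end{equation}
If both alternatives fail, then $\eta\in\co(Wx)+B_r$ and $x\in\co(W\eta)+B_r$. Hence $|\ip\omega{x^+-\eta^+}|\le r|\omega|$ for every fundamental weight $\omega$.
\end{proof}

Fix $M>n+6\gamma$ and set
$$
\kappa_N(x,z)=N^n\,(1+Nd(x,z))^{-M},\qquad\psi_{(N)}(\lambda)=\psi(\lambda/N).
$$

\begin{proposition}\label{transfer}
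Let $m$ be a large enough integer and let $\psi\in q_L^m\,\PW(B_1)$. Then, for all $N\ge1$ and $x,\eta,\zeta,z\in\fa$,
\begin{equation}\label{PQbound}
\begin{aligned}
|P_{\psi_{(N)}}(x,\eta)|\,A^L(\eta)&\lesssim\theta_N(\eta)^{-1}\,\kappa_N(x,\eta),\\
|Q_{\psi_{(N)}}(\zeta,z)|\,A(z)&\lesssim\theta_N(\zeta)\,\kappa_N(\zeta,z).
\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
Write $q=q_L$ and
$$
I(g)=P_{g_{(N)}}(x,\eta),\qquad
p_N(\lambda)=N^{-2\delta}\,\frac{\nu(N\lambda)}{\nu^L(N\lambda)},\qquad
\mathcal E=\frac{N^{n+2\gamma^L}}{\Theta_N(x)\,\Theta^L_N(\eta)}.
$$
By \eqref{PQ}, $Q_{g_{(N)}}(-\eta,-x)=N^{2\delta}I(p_Ng)$. Fix an integer $M'\ge M+\gamma$. It suffices to prove that
\begin{equation}\label{goal}
|I(p_N^{\,e}\psi)|\lesssim(1+Nd(x,\eta))^{-M'}\,\mathcal E\qquad\text{for }e=0,1.
\end{equation}
Indeed, by \eqref{ATheta}, the left hand sides of \eqref{PQbound} are then bounded by multiples of
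$$
\frac{N^n\,\theta_N(\eta)^{-1}}{(1+Nd(x,\eta))^{M'}}\,\frac{\Theta_N(\eta)}{\Theta_N(x)}
\qquad\text{and}\qquad
\frac{N^n\,\theta_N(\zeta)}{(1+Nd(\zeta,z))^{M'}}\,\frac{\Theta_N(z)}{\Theta_N(\zeta)},
$$
and we conclude by \eqref{onesided} and \eqref{moderate}.

\emph{Step 1: size.} Let $\ell=|L_0^+|$. We claim that there are $m_0$ and $D_0$ such that
\begin{equation}\label{size}
|I(q^{m_0}g)|\lesssim\|g\|_*\,\mathcal E,\qquad\text{where }\ \|g\|_*=\max_{|a|\le\ell}\,\sup_{i\fa}\,(1+|\lambda|)^{D_0}|\partial^ag(\lambda)| .
\end{equation}
Let $W$ act on the variable $\lambda$ and let $\Delta_\alpha=\lambda_\alpha^{-1}(1-s_\alpha)$. Recall the Leibniz rule $\Delta_\alpha(FF')=(\Delta_\alpha F)F'+(s_\alpha F)\Delta_\alpha F'$. For a simple root $\alpha$ of $R_0$, \eqref{hecke} gives
$$
\Delta_\alpha G_\lambda(x)=\frac{G_\lambda(x)-G_\lambda(s_\alpha x)}{\lambda_\alpha+b_\alpha}.
$$
Consider the sums $\sum_wm_w(\lambda)G_\lambda(wx)$ in which the $m_w$ and all their derivatives are bounded on $i\fa$. This class is stable under $s_\alpha$ and $\Delta_\alpha$ for simple $\alpha$, hence for all $\alpha\in R_0$ by conjugation. So $|SG_\lambda(x)|\lesssim|\mathbf G_\lambda(x)|$ on $i\fa$ for each word $S$ in these operators. The same holds for $L$.

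The operators $\tilde s_\alpha=s_\alpha-b_\alpha\Delta_\alpha$, with $\alpha$ simple in $L_0$, generate the usual Demazure--Lusztig representation $w\mapsto\tilde w$ of $W_L$. It satisfies
$$
\sum_{w\in W_L}\tilde w=\sum_{w\in W_L}w\circ\prod_{\alpha\in L_0^+}\Bigl(1-\frac{b_\alpha}{\lambda_\alpha}\Bigr).
$$
Indeed, both sides take $W_L$-invariant values, and the longest element has the same coefficient on both sides. Consequently
$$
\int_{i\fa}F\,\nu^L\,d\lambda=\frac1{|W_L|}\sum_{w\in W_L}\int_{i\fa}(\tilde wF)\,\sigma^L\,d\lambda .
$$
Apply this to $F=(q^{m_0}g)_{(N)}\,G_\bullet(x)\,G^L_\bullet(-\eta)$ and expand by the Leibniz rule. The factor $q^{m_0}$ is $W_L$-invariant. The factor $g_{(N)}$ receives at most $\ell$ divided differences, and each of them contributes a factor $1/N\le1$. Thus
$$
|I(q^{m_0}g)|\lesssim\|g\|_*\int_{i\fa}\frac{|q(\lambda/N)|^{m_0}}{(1+|\lambda|/N)^{D_0}}\,|\mathbf G_\lambda(x)|\,|\mathbf G^L_\lambda(-\eta)|\,\sigma^L(\lambda)\,d\lambda .
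$$
If $2m_0\ge\max\{1,\bar k_\alpha\}$ for all $\alpha$, then \eqref{sigma} gives
$$
|q(\lambda/N)|^{m_0}\,\sigma^L\lesssim N^{-\delta}\,(1+|\lambda|/N)^{m_0|R|}\,\sqrt{\sigma\,\sigma^L}.
$$
For $D_0$ large, \eqref{size} follows from the Cauchy--Schwarz inequality and from Lemma \ref{diag} for $R$ and for $L$.

\emph{Step 2: symbols.} Given $J$, if $m'$ is large enough, then the derivatives of order $\le J$ of $q^{m'}p_N^{\pm1}$ have polynomial growth on $i\fa$, uniformly in $N\ge1$. To see this, note that this function is, up to a constant, a product of factors $t^{2m'}\bigl(N^{-2\bar k_\alpha}\nu_\alpha(Nt)\bigr)^{\pm1}$ with $t=\lambda_\alpha$. By Cauchy's estimates, the $j$-th derivative of such a factor is $O(|t|^{2m'\pm2\bar k_\alpha-j})$ for $|Nt|\ge1$ and $O(N^{j-2m'\mp2\bar k_\alpha})$ for $|Nt|\le1$.

Fix $m_1$ such that this applies with $J=\ell$ and $m'=m_1-m_0$. Take $m$ so large that it applies with $J=\ell+M'$ and $m'=m-m_1$.

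\emph{Step 3: decay.} Let $t=Nd(x,\eta)/2C_0$. If $t\le1$, then \eqref{goal} follows from Steps 1 and 2. Assume $t>1$. By Lemma \ref{vanish}, there is $j\in\{0,1\}$ such that $I(p_N^{\,j}h)=0$ for all $h\in\PW(B_t)$. Write
$$
p_N^{\,e}\psi=p_N^{\,j}\,q^{m_1}g .
$$
By Step 2, the derivatives of $g$ of order $\le\ell+M'$ decrease rapidly, uniformly in $N$.

Choose $\beta\in\PW(B_1)$ whose integral over $i\fa$ is $1$ and whose other moments vanish. Let $g_t$ be the convolution of $g$ with $t^n\beta(t\,\cdot)$ on $i\fa$. Then $g_t\in\PW(B_t)$, and Taylor's formula gives $\|p_N^{\,j}q^{m_1-m_0}(g-g_t)\|_*\lesssim t^{-M'}$. Since $I(p_N^{\,j}q^{m_1}g_t)=0$, \eqref{goal} follows from \eqref{size}.
\end{proof}

\subsection*{The support}

\begin{proposition}\label{support}
The distribution $\mu_{x,y}$ is supported in $H(x,y)$.
\end{proposition}

\begin{proof}
By (H3), the set $\Omega=\{(x,y,z)\in\fa^3:z\notin H(x,y)\}$ is open. We first show that $\mu_{x,y}$ has an analytic kernel on $\Omega$. For this we use Gaussian windows, as is customary in analytic microlocal analysis \cite{Sj}. In Steps 1 and 2, $(x,y,z)$ stays in a compact subset of $\Omega$. All constants may depend on this subset, and $c>0$ may change from line to line.

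\emph{Step 1: exponential decay.} Let $\xi\in i\fa$ with $N/2\le|\xi|\le4N$. Let $g(\lambda)=e^{\ip{\lambda-\xi}{\lambda-\xi}/3N}$, which equals $e^{-|\lambda-\xi|^2/3N}$ on $i\fa$. We claim that
\begin{equation}\label{gauss}
K_{g^3}(x,y,z)=O(e^{-cN}).
\end{equation}
By compactness of the unit sphere, we can choose $L$ so that $|\xi_\alpha|\gtrsim N$ for all $\alpha\notin L$. Let $\chi$ be a smooth cutoff, equal to $1$ near $0$. Take its support so small that $|\lambda_\alpha|\gtrsim N$ for $\alpha\notin L$ on the support of
$$
g_j(\lambda)=\chi\Bigl(\frac{\lambda-\xi}N\Bigr)\,g(\lambda)\,\Bigl(\frac{\nu(\lambda)}{\nu^L(\lambda)}\Bigr)^j,\qquad j=0,\pm1 .
$$
All Schwartz seminorms of $g-g_0$ are $O(e^{-cN})$.

Fix $\varepsilon>0$ and consider $f_j(v)=(2\pi)^{-n}\int_{i\fa}g_j(\lambda)e^{-\ip\lambda v}d\lambda$ for $|v|\ge\varepsilon/2$. Let $0\le\chi_1\le1$ be a cutoff, equal to $1$ near $0$ and supported in the interior of $\{\chi=1\}$. Deform the contour by
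$$
\lambda\longmapsto\lambda+\varepsilon N\,\chi_1\Bigl(\frac{\lambda-\xi}N\Bigr)\frac v{|v|}.
$$
In the region swept out, $(\nu/\nu^L)^j$ is holomorphic and bounded by a power of $N$. On the new contour, $g(\lambda)e^{-\ip\lambda v}$ has modulus at most
$$
\exp\Bigl(-\frac{|\lambda-\xi|^2}{3N}-\frac{\varepsilon^2N}6\,\chi_1\Bigl(\frac{\lambda-\xi}N\Bigr)\Bigr)\le e^{-cN}.
$$
The same argument applies to every $v^a\partial^bf_j$, so all these functions are $O(e^{-cN})$ for $|v|\ge\varepsilon/2$. Multiply $f_j$ by a cutoff which equals $1$ on $B_{\varepsilon/2}$ and is supported in $B_\varepsilon$. We obtain $h_j\in\PW(B_\varepsilon)$ such that all Schwartz seminorms of $h_j-g_j$ on $i\fa$ are $O(e^{-cN})$.

By \eqref{tube} and \eqref{PQ},
\begin{align*}
P_{h_0}(x,\eta)&=Q_{h_{-1}}(-\eta,-x)+O(e^{-cN}),\\
Q_{h_0}(\zeta,z)&=P_{h_1}(-z,-\zeta)+O(e^{-cN}).
\end{align*}
Lemma \ref{vanish} now shows that $P_{h_0}$ and $Q_{h_0}$ are $O(e^{-cN})$ when their two arguments are at distance $d>C_0\varepsilon$. They are everywhere bounded by a power of $N$.

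Apply \eqref{descent} to $K_{h_0^3}=K_{g^3}+O(e^{-cN})$. By \eqref{onesided}, $\eta$ and $\eta'$ stay in a bounded set. By induction, the measures $\mu^L_{\eta,\eta'}$ are uniformly bounded and $\zeta\in H(\eta,\eta')$. If $d(x,\eta)$, $d(y,\eta')$ and $d(\zeta,z)$ were all at most $C_0\varepsilon$, then (H3) would give $z\in H(x,y)+B_{3C_0\varepsilon}$. This is impossible when $\varepsilon$ is small, and \eqref{gauss} follows.

\emph{Step 2: analyticity.} On $i\fa$, let $\Gamma_N(\lambda)=(\pi N)^{-n/2}e^{-|\lambda|^2/N}$, let $\mathbf 1_N$ be the indicator function of $\{|\lambda|\le N\}$, and let $u_N=\mathbf 1_N*\Gamma_N$. Then
$$
u_{2N}-u_N=v_N*\Gamma_N,\qquad\text{where }\ v_N=\mathbf 1_{2N}*\Gamma_N-\mathbf 1_N .
$$
We have $|v_N|\le1$. Outside the shell $N/2\le|\xi|\le4N$, the integral of $|v_N(\xi)|$ against any fixed power of $N+|\xi|$ is $O(e^{-cN})$. Hence \eqref{gauss} yields $K_{u_{2N}}-K_{u_N}=O(e^{-cN})$.

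By \eqref{tube}, this difference is holomorphic and $O(e^{CN})$ in a fixed complex neighborhood of $\fa^3$. By the two constants theorem, applied in one variable at a time, it is $O(e^{-cN})$ in a small complex neighborhood of each point of $\Omega$. Thus $K_{u_N}$ converges along $N=2^j$, locally uniformly on $\Omega$, to a real analytic function $K$. Since $u_N\to1$ boundedly, $\mu_{x,y}=K(x,y,\cdot)A$ outside $H(x,y)$.

\emph{Step 3: vanishing.} The function $K_h$ is symmetric in $(x,y,-z)$. For $h\in\PW(B_r)$ it vanishes when $|z|>|x|+|y|+r$. Letting $h\to1$ and $r\to0$, we see that $K=0$ on the open set where one of $|x|,|y|,|z|$ exceeds the sum of the other two.

Let $(x,y,z)\in\Omega$. By (H1), there is a linear form $\ell_1+\ell_2+\ell_3$ on $\fa^3$ which is nonpositive on the Horn cone, while $\ell_1(x^+)+\ell_2(y^+)+\ell_3(z^+)>0$. One of these three terms is positive. Multiply the corresponding variable by $t\ge1$. The triple stays in $\Omega$, and for large $t$ it enters the open set above. By analyticity, $K(x,y,z)=0$.
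\end{proof}

\subsection*{Proof of Theorem \ref{main}}

\emph{Step 1: decomposition.} Choose $m$ such that Proposition \ref{transfer} holds for all $L$. For $\lambda\in\fa_{\mathbb C}\smallsetminus\{0\}$, the roots orthogonal to $\lambda$ form a proper parabolic subsystem $L$, and $q_L(\lambda)\ne0$. By the Nullstellensatz, some power $\ip\lambda\lambda^p$ belongs to the ideal generated by the $q_L^{3m}$.

Take a radial function $\phi_1\in\PW(B_{1/p})$ with $\phi_1(0)=1$. Put
$$
b=1-(1-\phi_1)^p,\qquad a=b_{(2)},\qquad\phi=b^3,\qquad\psi=\phi_{(2)}-\phi .
$$
Then $a,b\in\PW(B_1)$. The function $a-b$ is radial and vanishes to order $2p$ at $0$, so it belongs to $\ip\lambda\lambda^p\,\PW(B_1)$. Therefore $\psi=(a-b)(a^2+ab+b^2)$ is a finite sum of products $\psi_1\psi_2\psi_3$, where in each product the three factors lie in $q_L^m\,\PW(B_1)$ for the same $L$.

Fix $x,y$. Let $\mathcal K_0=K_\phi(x,y,\cdot)$ and $\mathcal K_N=K_{\psi_{(N)}}(x,y,\cdot)$ for $N=1,2,4,\dots$ In the sense of distributions,
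\begin{equation}\label{series}
\mu_{x,y}=\mathcal K_0A+\sum\nolimits_N\mathcal K_NA .
\end{equation}

\emph{Step 2: low frequencies.} Let $f_v=\J[\phi\,e^{\ip\bullet v}]$ for $v\in\fa$. By duality, \eqref{bessel} and \eqref{sigma},
$$
\int_\fa|f_v|^2A\lesssim\int_{i\fa}|\phi|^2\,\frac{|\nu|^2}\sigma\,d\lambda\lesssim1 .
$$
The support of $f_v$ lies in $\co(Wv)+B_3$. The dominant points of this set belong to $v^++c\rho-\sum_{\alpha\in R^+}\mathbb R_+\alpha$, for a constant $c$. Since $A(z)\le e^{2\ip\rho z}$ for dominant $z$, the integral of $A$ over the support is $\lesssim e^{2\varrho(v)}$. Hence $\int|f_v|A\lesssim e^{\varrho(v)}$. As $\mathcal K_0=\iint f_{v+v'}\,d\pi_x(v)\,d\pi_y(v')$, Lemma \ref{laplace} gives $\int|\mathcal K_0|A\lesssim1$.

\emph{Step 3: high frequencies.} Put
$$
\Lambda_N(\eta,\eta',\zeta)=\frac{\theta_N(\zeta)}{\theta_N(\eta)\,\theta_N(\eta')}.
$$
By \eqref{descent}, Proposition \ref{transfer} and the induction hypothesis, we have for every Borel set $Z$
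\begin{equation}\label{piece}
\begin{aligned}
\int_Z|\mathcal K_N|A\lesssim\sum_L\iint&\kappa_N(x,\eta)\,\kappa_N(y,\eta')\\
&\times\sup_{\zeta\in H^L(\eta,\eta')}\Bigl\{\Lambda_N(\eta,\eta',\zeta)\int_Z\kappa_N(\zeta,z)\,dz\Bigr\}\,d\eta\,d\eta' .
\end{aligned}
\end{equation}
Here $\Lambda_N\le1$, by Lemma \ref{horn}(i).

Let $\alpha_1,\dots,\alpha_n$ be the simple roots of $R$. Let $\mathcal S$ consist of $0$, $1$ and those of the coordinates $\ip{\alpha_i}{x^+}$, $\ip{\alpha_i}{y^+}$ which lie in $[0,1]$. Given $N$, let $s$ and $t$ be the consecutive elements of $\mathcal S$ with
$$
s<1/N\le t .
$$
Define $x'$ and $y'$ from $x^+$ and $y^+$ by replacing every coordinate $\le s$ by $0$. Then $d(x,x')+d(y,y')\lesssim s$, and every nonzero value of a root at $x'$ or $y'$ has modulus at least $t$.

\emph{Case 1:} there are $L$, $\eta_0\in Wx'$, $\eta_0'\in Wy'$ and $\zeta_0\in H^L(\eta_0,\eta_0')$ such that $\delta(\zeta_0)>\delta(\eta_0)+\delta(\eta_0')-k_*$.

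By Lemma \ref{horn}(ii) and (H3), $H(x,y)$ is covered by $|W|$ slabs of width $\lesssim s$. The integral of $\kappa_N(\zeta,\cdot)$ over such a slab is $\lesssim Ns$. Thus \eqref{piece} gives
\begin{equation}\label{case1}
\int_{H(x,y)}|\mathcal K_N|A\lesssim Ns .
\end{equation}

\emph{Case 2:} there are no such data.

Let $\zeta\in H^L(\eta,\eta')$. Choose $\eta_0\in Wx'$ closest to $\eta$ and $\eta_0'\in Wy'$ closest to $\eta'$, and let $r=|\eta-\eta_0|+|\eta'-\eta_0'|$. By (H3) for $L$, there is $\zeta_0\in H^L(\eta_0,\eta_0')$ with $|\zeta-\zeta_0|\le r$. Since $Ns<1$,
$$
1+Nr\lesssim(1+Nd(x,\eta))\,(1+Nd(y,\eta')).
$$
Note that $1\le1/t\le N$. The exponential factors cancel in $\omega=\theta_N/\theta_{1/t}$. So moving the argument of $\omega$ by at most $r$ changes its value by a factor $\lesssim(1+Nr)^{2\gamma}$. Moreover
$$
\omega(\zeta_0)\le(Nt)^{\delta(\zeta_0)},\qquad\omega(\eta_0)\asymp(Nt)^{\delta(\eta_0)},\qquad\omega(\eta_0')\asymp(Nt)^{\delta(\eta_0')}.
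$$
As $\Lambda_{1/t}(\eta,\eta',\zeta)\le1$, we obtain
$$
\Lambda_N(\eta,\eta',\zeta)\le\frac{\omega(\zeta)}{\omega(\eta)\,\omega(\eta')}\lesssim(1+Nr)^{6\gamma}\,(Nt)^{-k_*}.
$$
Since $M>n+6\gamma$, \eqref{piece} gives
\begin{equation}\label{case2}
\int_\fa|\mathcal K_N|A\lesssim(Nt)^{-k_*}.
\end{equation}

\emph{Step 4: conclusion.} There are at most $2n+1$ pairs $(s,t)$. For each of them, the sum of $Ns+(Nt)^{-k_*}$ over the dyadic $N$ with $s<1/N\le t$ is bounded in terms of $k_*$ alone. By \eqref{case1} and \eqref{case2},
\begin{equation}\label{total}
\int_{H(x,y)}\Bigl(|\mathcal K_0|+\sum\nolimits_N|\mathcal K_N|\Bigr)A\le C(R,k).
\end{equation}

For large $N$ we have $s=0$, $x'=x^+$ and $y'=y^+$. Case 1 is then impossible if $x$ and $y$ are regular, because $\delta(\zeta_0)\le\delta=\delta(\eta_0)=\delta(\eta_0')$ and $\delta\ge k_*$. It is also impossible if $H(x,y)$ has an interior point, by Lemma \ref{horn}(ii). In these two situations, \eqref{case2} shows that the series \eqref{series} converges in $L^1(\fa)$. Its partial sums are supported in a fixed ball, and their integrals against $G_\lambda$ equal $\phi(\lambda/N)G_\lambda(x)G_\lambda(y)$. So $\mu_{x,y}$ is an absolutely continuous measure which satisfies the product formula. It is carried by $H(x,y)$, by Proposition \ref{support}. Hence $\|\mu_{x,y}\|\le C(R,k)$, by \eqref{total}.

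Arbitrary $x,y$ are limits of regular points. Weak compactness and uniqueness give the product formula, the same bound and weak continuity in general. The measure is real by uniqueness, since $G_\lambda$ is real for $\lambda\in\fa$. Its mass is $1$ because $G_{-\rho}=1$. Finally, if $H(x,y)$ has no interior point, it is a null set by (H1), and $\mu_{x,y}$ is singular. \qed

\section{Product formula for the Dunkl kernel}

In this section $R$ is the reduced root system of any finite reflection group $W$, and $k\ge0$. The Dunkl kernel $E_\lambda(x)$ is defined by \eqref{eigen}, with $T_\xi$ replaced by
$$
D_\xi f(x)=\partial_\xi f(x)+\sum_{\alpha\in R^+}k_\alpha\ip\alpha\xi\,\frac{f(x)-f(s_\alpha x)}{\ip\alpha x}.
$$
It is entire and symmetric in $(\lambda,x)$. It satisfies $E_{w\lambda}(wx)=E_\lambda(x)$ and $E_{t\lambda}(x)=E_\lambda(tx)$, and it is bounded on $i\fa\times\fa$.

\begin{theorem}\label{rational}
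There are real measures $\mu_{x,y}$, with $\|\mu_{x,y}\|\le C(R,k)$, such that
$$
E_\lambda(x)\,E_\lambda(y)=\int_\fa E_\lambda(z)\,d\mu_{x,y}(z)\qquad\forall\,x,y\in\fa,\ \forall\,\lambda\in\fa_{\mathbb C}.
$$
The measure $\mu_{x,y}$ is supported in $S(x,y)=\{z:d(z,x)\le|y|,\ d(z,y)\le|x|\}$. If $R$ is crystallographic, it is supported in $H(x,y)$.
\end{theorem}

\begin{proof}
If $R$ is crystallographic, then $G_{\lambda/\varepsilon}(\varepsilon x)\to E_\lambda(x)$ locally uniformly as $\varepsilon\to0$ \cite{dJ2}. Dilate the measures $\mu_{\varepsilon x,\varepsilon y}$ of Theorem \ref{main} by $1/\varepsilon$. They are uniformly bounded and carried by $H(x,y)$, which lies in $S(x,y)$ by (H3). Any weak limit point has the required properties.

In general we argue by induction on the rank. By discarding roots and taking tensor products, we may assume that $k>0$ and that $R$ spans $\fa$ and has type $I_2(m)$ with $m\ge5$, $H_3$ or $H_4$. The case where $x$ or $y$ vanishes is trivial. By symmetry and scaling we may assume $1=|x|\le|y|$.

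We use the notation of Section 3, with $E$ in place of $G$ and with
$$
A(x)=\prod_{\alpha\in R^+}|\ip\alpha x|^{2k_\alpha},\qquad\Theta_N(x)=\prod_{\alpha\in R^+}(1+N|\ip\alpha x|)^{k_\alpha},
$$
and $\nu(\lambda)=\sigma(\lambda)=c_0A(i\lambda)$. Then $\F$ and $\J$ are mutually inverse on the Schwartz space, and the Plancherel formula holds \cite{dJ1}. Lemma \ref{diag} holds with the same proof. The estimate \eqref{moderate} holds for all $x,z$, and \eqref{descent} holds for smooth compactly supported multipliers.

\emph{Step 1: support.} If $F\in\PW(B_r)$, then $\J F$ is supported in $B_r$ \cite{dJ2}. By the support theorem for translations in \cite{DH}, $\J[F\,E_\bullet(y)]$ is then supported in $Wy+B_r$. Take $F=h_{(N)}E_\bullet(x)\in\PW(B_{|x|+1/N})$, where $h\in\PW(B_1)$ and $h(0)=1$, and let $N\to\infty$. Doing the same with $x$ and $y$ exchanged, we see that the distribution $\mu_{x,y}$ is supported in $S(x,y)$.

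\emph{Step 2: the bounds \eqref{PQbound} hold for every $M$ and every $\psi\in C_c^\infty(\{q_L\ne0\})$.} The Cauchy--Schwarz inequality and Lemma \ref{diag} give $|P_{\psi_{(N)}}(x,\eta)|\lesssim\mathcal E$, as in \cite[Proposition 3.7]{DH}. Let $D^L_\xi$ act on the variable $\lambda$ and write $h=\psi_{(N)}$. Then
\begin{align*}
(D^L_\xi-\ip\xi x)[h\,E_\lambda(x)]={}&(\partial_\xi h)\,E_\lambda(x)+\sum_{\alpha\in L^+}k_\alpha\ip\alpha\xi\,\frac{h-s_\alpha h}{\ip\alpha\lambda}\,E_\lambda(s_\alpha x)\\
&-\sum_{\alpha\in R^+\smallsetminus L}k_\alpha\ip\alpha\xi\,\frac h{\ip\alpha\lambda}\,\{E_\lambda(x)-E_\lambda(s_\alpha x)\}.
\end{align*}
The operator $D^L_\xi$ is skew-symmetric with respect to $\sigma^L$. Hence $N\ip\xi{\eta-x}P_{\psi_{(N)}}(x,\eta)$ is a finite sum of terms $P_{\psi'_{(N)}}(wx,\eta)$, with $w\in W$ and with $\psi'\in C_c^\infty(\{q_L\ne0\})$ independent of $N,x,\eta$. Iterating, we obtain \eqref{goal} for $e=0$. The case $e=1$ follows, since $p_N=\sigma/\sigma^L$ is independent of $N$ and smooth on $\{q_L\ne0\}$.

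\emph{Step 3: counting roots.} Write $k(Y)=\sum_{\alpha\in Y\cap R^+}k_\alpha$. For all proper parabolic subsystems $X$ and $L$,
\begin{equation}\label{count}
2\,k(X\smallsetminus L)<k(R\smallsetminus L)=\delta .
\end{equation}
In type $I_2(m)$, each of $X$ and $L$ has at most one positive root. The set $R^+\smallsetminus L$ has at least four elements, and at least two in each $W$-orbit. In type $H_4$, $k$ is constant, $|R^+|=60$ and $|X^+|,|L^+|\le15$. In type $H_3$, $k$ is constant, $|R^+|=15$ and $|X^+|,|L^+|\le5$. So \eqref{count} could fail only for two disjoint subsystems of type $I_2(5)$. These do not exist, because any two fivefold axes of the icosahedron lie in a common mirror.

Let $\zeta\in S^L(\eta,\eta')$ with, say, $t=|\eta'|\le|\eta|$. If $Nt\le1$, then $\theta_N(\zeta)\lesssim\theta_N(\eta)$, so $\Lambda_N(\eta,\eta',\zeta)\lesssim1$. Suppose $Nt>1$. There is a proper parabolic subsystem $X$ such that $|\ip\alpha\eta|\gtrsim|\eta|\ge t$ for $\alpha\notin X$. There is likewise such an $X'$ for $\eta'$. Thus
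\begin{gather*}
\theta_N(\zeta)\lesssim(Nt)^\delta\,\theta_{1/t}(\eta),\qquad
\theta_N(\eta)\gtrsim(Nt)^{\delta-k(X\smallsetminus L)}\,\theta_{1/t}(\eta),\\
\theta_N(\eta')\gtrsim(Nt)^{\delta-k(X'\smallsetminus L)}.
\end{gather*}
By \eqref{count}, there is $c>0$ such that, in all cases,
$$
\Lambda_N(\eta,\eta',\zeta)\lesssim(1+Nt)^{-c}\lesssim N^{-c}\,(1+Nd(x,\eta))^c\,(1+Nd(y,\eta'))^c .
$$
The last inequality uses $|x|,|y|\ge1$.

\emph{Step 4: summation.} Take $\phi\in C_c^\infty(i\fa)$ equal to $1$ near $0$. By a partition of unity, $\psi=\phi_{(2)}-\phi$ is a finite sum of products of three functions in some $C_c^\infty(\{q_L\ne0\})$. We obtain \eqref{series}, and \eqref{piece} with $S^L$ in place of $H^L$. By Step 3, $\int_\fa|\mathcal K_N|A\lesssim N^{-c}$, which is summable.

The function $\mathcal K_0$ is a Schwartz function, and $\int|\mathcal K_0|^2A\lesssim\Theta_1(y)^{-2}$ by Lemma \ref{diag}. As $S(x,y)\subset Wy+B_1$, we have $\int_{S(x,y)}A\lesssim\Theta_1(y)^2$. Hence $\int_{S(x,y)}|\mathcal K_0|A\lesssim1$. Together with Step 1, this shows that $\mu_{x,y}$ is a measure with $\|\mu_{x,y}\|\lesssim1$. The product formula holds on $i\fa$, and thus everywhere by analytic continuation. As before, uniqueness implies that $\mu_{x,y}$ is real and weakly continuous in $(x,y)$.
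\end{proof}

\section{Generalized translations and convolution product}

We treat the trigonometric and the rational settings together. Let $C=\sup_{x,y}\|\mu_{x,y}\|$, and let $\|\cdot\|_p$ be the norm of $L^p(\fa,A(x)\,dx)$. Following \cite{AAS}, set
$$
\tau_xf(y)=\int_\fa f\,d\mu_{x,y},\qquad f*g(x)=\int_\fa\tau_xf(-y)\,g(y)\,A(y)\,dy .
$$

\begin{corollary}
Let $1\le p,q,r\le\infty$ with $\frac1p+\frac1q=1+\frac1r$. For all $x\in\fa$ and $f,g\in C_c^\infty(\fa)$,
$$
\|\tau_xf\|_p\le C\,\|f\|_p,\qquad\|f*g\|_r\le C\,\|f\|_p\,\|g\|_q .
$$
In particular, $L^1(\fa,A(x)\,dx)$ is a commutative Banach algebra under $*$, for the norm $C\|\cdot\|_1$.
\end{corollary}

\begin{proof}
The first bound is clear for $p=\infty$. By \eqref{mu},
$$
f*g(x)=\int_{i\fa}\F\check f(\lambda)\,\F\check g(\lambda)\,G_\lambda(x)\,\nu(\lambda)\,d\lambda ,
$$
with $E_\lambda$ in place of $G_\lambda$ in the rational case. So $*$ is commutative and associative. Commutativity gives
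$$
\Bigl|\int_\fa\tau_xf(-y)\,g(y)\,A(y)\,dy\Bigr|\le\|f\|_1\,\|\tau_xg\|_\infty\le C\,\|f\|_1\,\|g\|_\infty ,
$$
which is the case $p=1$. The other values of $p$ follow by interpolation.

Since $\tau_xf(-y)=\tau_{-y}f(x)$, the inequalities of Minkowski and H\"older give $\|f*g\|_p\le C\|f\|_p\|g\|_1$ and $\|f*g\|_\infty\le C\|f\|_p\|g\|_{p'}$. Interpolating in $g$ completes the proof.
\end{proof}

\end{document}
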